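# The Optimal Rate of Gaussian Approximation for Many Groupwise Effects under Arbitrary Covariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Simultaneous inference on subgroup treatment effects replaces a vector of $d$ statistics, built from $n$ independent clusters, by a Gaussian vector. When subgroups overlap, share clusters, or are compared in pairs, the covariance can be singular. We show that, for bounded summands and every covariance matrix, the approximation error over rectangles is at most of order $\{\log^3(dn)/n\}^{1/2}$. When $d$ is at least a power of $n$, this matches the known lower bound in both $n$ and $d$, with no extra logarithmic factor. We also show that estimating the covariance costs no more than this. The same rate therefore holds for the coverage of cluster-robust maxT intervals, up to the usual nuisance remainders.

## 1 Introduction

### 1.1 Motivation: Many Subgroups and a Singular Covariance

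Park and Kang (2019) study the average treatment effects $\tau_1^*,\ldots,\tau_G^*$ in pre-defined subgroups. For clustered data, they estimate the joint covariance of their estimators and take a critical value from the maximum of correlated Gaussians. Their theory keeps $G$ fixed.

An investigator who wants to locate heterogeneity will often use many subgroups, let them overlap, and compare them with each other. The number $d$ of statistics can then exceed the number of clusters. Their covariance is typically singular: the $\binom G2$ pairwise differences, for example, have rank at most $G-1$. How many such comparisons can a sample support, and how accurate is the inference? Both questions ask for the rate in the high-dimensional central limit theorem under an arbitrary covariance.

### 1.2 Nonsingular Versus Arbitrary Covariance

Suppose each standardized statistic is a sum of $n$ independent terms bounded by $b$, so that typically $b\asymp n^{-1/2}$. Put $\ell=\log(edn)$. Existing bounds on the error over rectangles are of two kinds.

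The first kind allows any correlation structure. Chernozhukov, Chetverikov and Kato (2013, 2017) obtained the exponents $n^{-1/8}$ and $n^{-1/6}$. Chernozhukov, Chetverikov, Kato and Koike (2022) obtained $(b^2\ell^5)^{1/4}$. A preprint of Gao and Zhang (2026), cited here from memory, reaches $n^{-1/3}$ up to logarithms by means of a Gaussian surface bound.

The second kind restricts the covariance. Following Fang and Koike (2021), Lopes (2022), and Kuchibhotla and Rinaldo (2020), Chernozhukov, Chetverikov and Koike (2023) proved the bound $b(\log d)^{3/2}(\log n)/\lambda_{\min}$. Here $\lambda_{\min}$ is the smallest eigenvalue of the correlation matrix. Fang, Koike, Liu and Zhao (2023) replaced $\lambda_{\min}$ by conditions on small principal submatrices. Fang and Koike (2021) showed that $\{\log^3 d/n\}^{1/2}$ cannot be improved, even for independent coordinates.

This paper proves (a) the bound $Cb\ell^{3/2}$ for every covariance, (b) the same bound for the effect of estimating the covariance, and (c) the resulting coverage guarantee. To my knowledge, (a) is the first bound of optimal order without a condition on the correlations. For $d\ge n$, it also removes the factor $\log n$ from the nonsingular bound above.

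## 2 Simultaneous Inference for Groupwise Effects

### 2.1 Setup

Let $i=1,\ldots,n$ index independent clusters. Let $\theta_1,\ldots,\theta_d$ be groupwise effects or contrasts between them, with estimators $\widehat\theta_j$. Let $\phi_{ij}$ be the contribution of cluster $i$ to the linear expansion of $\widehat\theta_j-\theta_j$. Define
$$s_j^2=\sum_i{\rm Var}(\phi_{ij})>0,\qquad X_{ij}=\phi_{ij}/s_j,\qquad W=\sum_iX_i,\qquad \Sigma={\rm Cov}(W).$$
Let $Z\sim N(0,\Sigma)$ be independent of the data. Inequalities between vectors are coordinatewise. The letter $C$ denotes an absolute constant that may change from line to line.

**Assumption 2.1.** The vectors $X_1,\ldots,X_n\in\mathbb R^d$ are independent with mean zero. For all $i$ and $j$, we have $\Sigma_{jj}=1$ and $|X_{ij}|\le b$.

The vectors need not be identically distributed, and $\Sigma$ may have any rank. The assumption forces $b\ge n^{-1/2}$, so $d/b\le e^{\ell-1}$.

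For the nonparametric estimator of Park and Kang, $\phi_{ig}$ is the sum of the centered doubly robust scores of the units of cluster $i$ in subgroup $g$, divided by the expected subgroup size $N_g$. Suppose that units share a marginal law, outcomes are bounded, overlap holds, clusters have at most $k$ units, and $N_gs_g^2$ is bounded below. Then one can take $b$ of order $k/\sqrt{\min_gN_g}$.

### 2.2 The maxT Intervals

Let $\widehat\phi_{ij}$ be the estimated contributions, and let $\widehat s_j^2=\sum_i\widehat\phi_{ij}^2$ be the cluster-robust variances. Let $g_1,\ldots,g_n$ be independent standard normals, independent of the data. Let $\widehat q$ be the $(1-\alpha)$ quantile, given the data, of $\max_j|\sum_ig_i\widehat\phi_{ij}|/\widehat s_j$. The maxT intervals are $\widehat\theta_j\pm\widehat q\,\widehat s_j$.

**Assumption 2.2.** With probability at least $1-r_3$,
$$\max_j\big|(\widehat\theta_j-\theta_j)/s_j-W_j\big|\le r_1,\qquad \max_j\sum_i\big(\widehat\phi_{ij}/s_j-X_{ij}\big)^2\le r_2^2 .$$

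This assumption names the errors from linearization and nuisance estimation. Only Theorem 3.4 uses it.

## 3 Statistical Properties of the Procedure

### 3.1 Properties of the Gaussian Approximation

**Theorem 3.1.** *Under Assumption 2.1,*
$$\sup_A\big|\Pr(W\in A)-\Pr(Z\in A)\big|\le C\,b\,\{\log(edn)\}^{3/2},$$
*where the supremum is over all rectangles $A\subset\mathbb R^d$.*

Thus, for $b\asymp n^{-1/2}$, the approximation is consistent whenever $\log^3d=o(n)$.

The lower bound of Fang and Koike (2021) shows that the rate is sharp. To recall it, let the $\sqrt nX_{ij}$ be bounded and i.i.d. with third moment $\gamma_3\ne0$. Let $d\to\infty$ with $\log^3d=o(n)$, and choose $x$ with $\Pr(Z_1>x)=1/d$. Cramér's moderate deviation theorem gives $d\Pr(W_1>x)-1\sim\gamma_3x^3/(6\sqrt n)$. The error on $(-\infty,x]^d$ is therefore of order $\{\log^3d/n\}^{1/2}$.

The proof of Theorem 3.1 rests on two observations. First, each first partial derivative of a suitably smoothed orthant probability is, up to sign, log-concave. This bounds the third-order error by a Fisher information and one signed trace term, without inverting $\Sigma$. Second, moving each face by $O(b)$ times the logarithm of its boundary density creates a second-order gain proportional to the same Fisher information. The gain cancels that part of the error, and no face moves by more than $O(b\ell)$.

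The remaining ingredients are standard. The softmax, the Slepian–Stein interpolation, and the recursion in the unknown distance are as in the works of Section 1.2. Lemma B.3 applies the normal-cone argument of Nazarov (2003) to faces of codimension two. The shift in Lemma B.4 is a form of the classical sup- and inf-convolution.

**Corollary 3.2.** *If $|X_{ij}|\le b$ in Assumption 2.1 is weakened to ${\rm E}\exp(|X_{ij}|/b)\le2$, the error is at most $Cb\ell^{5/2}$.*

### 3.2 Properties of the Estimated Covariance

Let $\widehat\Sigma=\sum_iX_iX_i^\top$. For a covariance matrix $S$, let $\Phi_S(c)=\Pr\{\|N(0,S)\|_\infty\le c\}$.

**Theorem 3.3.** *Under Assumption 2.1, for every fixed $c$ with $\Phi_\Sigma(c)\ge2/5$,*
$$\Pr\big\{|\Phi_{\widehat\Sigma}(c)-\Phi_\Sigma(c)|>Cb\ell^{3/2}\big\}\le b .$$

General Gaussian comparison inequalities involve the square root of the largest entry of $\widehat\Sigma-\Sigma$, and so give only $n^{-1/4}$. Theorem 3.3 avoids this loss.

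### 3.3 Properties of the maxT Intervals

**Theorem 3.4.** *Under Assumptions 2.1 and 2.2, for every $\alpha\in(0,1/2]$,*
$$\Big|\Pr\big\{|\widehat\theta_j-\theta_j|\le\widehat q\,\widehat s_j\text{ for all }j\big\}-(1-\alpha)\Big|\le C\big(b\ell^{3/2}+r_1\ell^{1/2}+r_2\ell+r_3\big).$$

In the example of Section 2.1, the first term vanishes once the smallest expected subgroup size is large compared with $k^2\log^3(edn)$. This holds however the subgroups overlap each other or cut across clusters.

## 4 Conclusion

A singular covariance does not worsen the worst-case accuracy of Gaussian simultaneous inference. In practice, one can add overlapping subgroups and pairwise contrasts without checking an eigenvalue condition, provided that no cluster dominates any one statistic.

Three limitations remain. When $d$ is smaller than every power of $n$, the $\log n$ inside $\ell$ need not be sharp. The power $5/2$ in Corollary 3.2 is not claimed to be optimal. The remainders in Assumption 2.2 must be bounded separately for the learners in use.

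# Supplementary Material

Section A gives the cited results and the notation. Section B states the lemmas, Section C proves them, and Section D proves the theorems.

## A Details of the Main Paper

### A.1 Cited Results

We use Bernstein's inequality, Anderson's inequality, Prékopa's theorem, and the following three results. For a matrix $G$, write $G[v]=v^\top Gv$.

**(F1)** (Nazarov, 2003; Klivans, O'Donnell and Servedio, 2008; Chernozhukov et al., 2017.) A polyhedron with at most $d$ facets has Gaussian surface area at most $C\sqrt{\log(ed)}$. If $Z\in\mathbb R^d$ is centered Gaussian with all variances at least $1/4$, then for all $a$ and all $r>0$,
$$\Pr(Z\le a+r\mathbf 1)-\Pr(Z\le a)\le Cr\sqrt{\log(ed)} .$$

**(F2)** (Helffer and Sjöstrand, 1994, in variational form.) Let $\pi\propto e^{-V}$, where $V$ is smooth and $\nabla^2V\succeq I$ is bounded. For smooth $F$ with bounded gradient,
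$${\rm Var}_\pi F=\sup_w\int\big\{2\nabla F\cdot w-\nabla^2V[w]-\|\nabla w\|_{\rm HS}^2\big\}\,d\pi ,$$
where $w$ ranges over smooth, compactly supported vector fields.

**(F3)** (Boucheron, Bousquet, Lugosi and Massart, 2005, Theorems 2 and 4.) Let $\Xi$ be a function of independent $X_1,\ldots,X_n$. Let $\Xi_i'$ be its value when $X_i$ is replaced by an independent copy. Suppose $(\Xi-\Xi_i')_+\le\lambda_i$, where $\lambda_i$ is a function of $X_1,\ldots,X_n$. Then for $p\ge2$,
$$\|\Xi-{\rm E}\Xi\|_p\le C\sqrt p\,\Big\|\Big(\sum_i\lambda_i^2\Big)^{1/2}\Big\|_p+Cp\,\big\|\max_i\lambda_i\big\|_p .$$

### A.2 The Smoothed Orthant

Let $\Delta(a)=\Pr(W\le a)-\Pr(Z\le a)$ and $\rho=\sup_a|\Delta(a)|$. Take $K_1\ge1$, $K_2\ge5K_1$ and $K_3\ge2K_2$, to be chosen in that order. **Until they are chosen, constants $C$ do not depend on them.** Put
$$\epsilon=K_1b,\qquad\beta=\frac1{K_2b},\qquad\kappa=K_3b\ell,\qquad\eta=\frac{b^2}{d^2},\qquad\Lambda=\sqrt\ell+\frac\rho\kappa .$$
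Then $\epsilon\beta\le1/5$, $\beta\kappa\ge2\ell$ and $3\epsilon\ell\le\kappa$. In the lemmas we assume $\kappa\sqrt\ell\le1$, since otherwise $\rho\le1\le K_3b\ell^{3/2}$.

Define
$$m(x)=\beta^{-1}\log\sum_je^{\beta x_j},\qquad p_j=\partial_jm,\qquad\psi(r)=\frac1{1+e^{r/\kappa}},\qquad\omega=-\psi' .$$
Then $p$ is a probability vector and $0\le m(x)-\max_jx_j\le\kappa/2$. Also,
$$\omega(r)\le\kappa^{-1}\min(1/4,e^{-|r|/\kappa}),\qquad|\omega'|\le\omega/\kappa,\qquad(\log\omega)''=-2\omega/\kappa .$$

For $t\in[0,1]$, which we usually suppress, define
$$u_t(x)={\rm E}\,\psi\{m(x+\sqrt tZ)\},\qquad f_j=-\partial_ju={\rm E}\{\omega(m)p_j\},\qquad f=\sum_jf_j,\qquad B=\nabla^2u .$$
Inside such expectations, $m$ and $p$ are evaluated at $x+\sqrt tZ$. Finally, define
$$A_j=-\nabla^2\log f_j,\qquad \mathcal I[v]=\sum_jf_j\,(\partial_v\log f_j)^2,\qquad Q=\mathcal I+\sum_jf_jA_j .$$
Since $\nabla^2f_j[v]=f_j\{(\partial_v\log f_j)^2-A_j[v]\}$, we have
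$$Q=2\mathcal I-\nabla^2f. \tag{1}$$

## B Lemmas

**Lemma B.1.** (a) We have $A_j\succeq0$ and $\|\nabla\log f_j\|_1\le5\beta/2$. Moreover,
$$\sum_j\big|\nabla^2f_j[v]\big|\le Q[v]\le8\beta^2\sum_kf_kv_k^2 .$$
(b) If $r=\|x'-x\|_\infty\le1/\beta$, then for every $v$,
$$\big|\{Q(x')-Q(x)\}[v]\big|+\big|\{\mathcal I(x')-\mathcal I(x)\}[v]\big|\le C\beta r\,Q(x)[v],$$
$$\big|\{B(x')-B(x)\}[v]\big|\le Cr\,Q(x)[v].$$

**Lemma B.2.** There is a random vector $\Gamma$ such that $\psi\{m(x)\}=\Pr(x+\Gamma\le0)$ for all $x$, and ${\rm E}\|\Gamma\|_\infty\le C\kappa$.

We take $\Gamma$ independent of everything else.

**Lemma B.3.** Let $R(x)=\sum_{j<k}(1-\Sigma_{jk})\sqrt{1+\Sigma_{jk}}\,B_{jk}(x)$. For $t>0$,
$$R(x)\le\frac{C\ell}t\Pr\Big\{0\le\max_j(x+\Gamma+\sqrt tZ)_j\le\sqrt{t/\ell}\Big\}+\frac{d^2e^{-2\ell}}t .$$

**Lemma B.4.** Fix $\sigma\in\{-1,1\}$, and let $y_j(x)=\epsilon\log\{1+f_j(x)/\eta\}$. Then $0\le y_j\le3\epsilon\ell$. The equation $\mu=\nu+\sigma y(\nu)$ has a unique solution $\nu=\nu(\mu)$, which is smooth and $2$-Lipschitz for $\|\cdot\|_\infty$. The function
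$$\widetilde u_t(\mu)=u_t(\nu)-\sigma\sum_j\{\epsilon f_j(\nu)-\eta y_j(\nu)\}$$
has the following properties.

(a) $\nabla\widetilde u(\mu)=\nabla u(\nu)$ and $\partial_t\widetilde u(\mu)=\frac12{\rm tr}\{\Sigma B(\nu)\}$.

(b) $|\widetilde u(\mu)-u(\mu)|\le C\epsilon\ell f(\nu)$.

(c) $\sigma\{\nabla^2\widetilde u(\mu)-B(\nu)\}[v]\ge\frac23\epsilon\,\mathcal I(\nu)[v]-\epsilon\|v\|_2^2/d$.

(d) The vector field $V(\mu)=(\nabla f)(\nu)$ satisfies $|\{\nabla V(\mu)-\nabla^2f(\nu)\}[v]|\le6\epsilon\beta\,Q(\nu)[v]$.

For the last two lemmas, fix $a$ with $\|a\|_\infty\le C\sqrt\ell$, and fix $s\in(0,1)$. Put
$$t=1-s,\qquad \mu=\sqrt sW-a,\qquad\nu=\nu(\mu).$$
Let $X_i'$ be independent copies of the $X_i$, and let $\xi_i=X_i-X_i'$. For a matrix-valued function $G$, write
$$\mathcal S(G)=\frac12\sum_i{\rm E}\int_0^1G(\mu-\vartheta\sqrt s\,\xi_i)[\xi_i]\,d\vartheta,\qquad\overline G={\rm E}\,{\rm tr}\{\Sigma G(\nu)\}.$$
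The functional $\mathcal S$ is linear and preserves the order of quadratic forms. It maps the identity matrix to ${\rm tr}\,\Sigma=d$.

**Lemma B.5.** Every smooth vector field $V$ satisfies ${\rm E}\{W\cdot V(\mu)\}=\sqrt s\,\mathcal S(\nabla V)$. Also,
$$|\mathcal S(Q\circ\nu)-\overline Q|+|\mathcal S(\mathcal I\circ\nu)-\overline{\mathcal I}|\le C\beta b\,\overline Q,\qquad|\mathcal S(B\circ\nu)-\overline B|\le Cb\,\overline Q .$$

**Lemma B.6.** We have ${\rm E}f(\nu)\le C\Lambda$, including at $s=0$ and $s=1$. If $K_2/K_1$ exceeds an absolute constant, then
$$\overline Q\le4\overline{\mathcal I}+C\ell\Lambda/\sqrt t .$$

## C Proof of Lemmas in Section B

### C.1 Proof of Lemma B.1

**Step 1: Before Gaussian smoothing.** Write $\omega(m)p_j=e^{-h_j}$, where
$$h_j(x)=\chi\{m(x)\}-\beta x_j,\qquad\chi(r)=\beta r-\log\omega(r).$$
Since $\beta\kappa\ge2$, we have $\chi'\in[\beta/2,3\beta/2]$, $0<\chi''\le\beta^2/8$ and $|(\log\chi'')'|\le\beta/2$. The gradient $\nabla h_j=\chi'p-\beta e_j$ has $\ell_1$ norm at most $5\beta/2$. The Hessian $H=\nabla^2h_j$ does not depend on $j$, and
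$$0\le H[v]=\beta\chi'\,{\rm Var}_p(v)+\chi''\,(p\cdot v)^2\le\tfrac32\beta^2\sum_kp_kv_k^2 .$$

Let $\|z\|_\infty\le1$. Since $|\partial_z\log p_k|\le2\beta$ and ${\rm Var}_p(v)=\frac12\sum_{k,l}p_kp_l(v_k-v_l)^2$, we have $|\partial_z{\rm Var}_p(v)|\le4\beta{\rm Var}_p(v)$. Since $\partial_z(p\cdot v)=\beta\,{\rm Cov}_p(z,v)$, we also have
$$\chi''\,|\partial_z(p\cdot v)^2|\le\beta\chi''\{(p\cdot v)^2+{\rm Var}_p(v)\}\le\beta H[v].$$
With the bounds on $\chi$, these give $|\partial_zH[v]|\le6\beta H[v]$. Therefore $H(x')\preceq e^{6\beta r}H(x)$.

**Step 2: After Gaussian smoothing.** Write $\sqrt tZ=U\zeta$, where $\zeta$ has the standard Gaussian law $\gamma$. Let $\pi_{j,x}$ be the probability measure proportional to $e^{-h_j(x+U\zeta)}\gamma(d\zeta)$. Under $\pi_{j,x}$,
$$\partial_v\log f_j=-{\rm E}(\partial_vh_j),\qquad A_j[v]={\rm E}H[v]-{\rm Var}(\partial_vh_j).$$
Apply (F2) with $\nabla F=U^\top Hv$ and $\nabla^2V=I+U^\top HU$. This gives
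$$A_j(x)[v]=\inf_w\int\big\{H(x+U\zeta)[v-Uw]+\|w\|_2^2+\|\nabla w\|_{\rm HS}^2\big\}\,d\pi_{j,x}. \tag{2}$$
Hence $0\le A_j[v]\le{\rm E}_{\pi_{j,x}}H[v]$, and so $\sum_jf_jA_j[v]\le\frac32\beta^2\sum_kf_kv_k^2$. By Jensen's inequality,
$$\mathcal I[v]\le{\rm E}\Big\{\omega(m)\sum_jp_j(\chi'\,p\cdot v-\beta v_j)^2\Big\}\le\tfrac{25}4\beta^2\sum_kf_kv_k^2 .$$
Part (a) follows.

**Step 3: Stability.** The density of $\pi_{j,x'}$ with respect to $\pi_{j,x}$ is at most $e^{5\beta r}$. The integrand in (2) is nonnegative, so Step 1 gives $A_j(x')\preceq e^{11\beta r}A_j(x)$. The same holds with $x$ and $x'$ exchanged. Also, $f_j$ changes by a factor of at most $e^{5\beta r/2}$.

Since $A_j[x'-x]\le\frac32\beta^2r^2$ everywhere, integrating along the segment and using Cauchy–Schwarz gives
$$|\partial_v\log f_j(x')-\partial_v\log f_j(x)|\le C\beta r\sqrt{A_j(x)[v]} .$$
These three facts prove the bounds for $Q$ and $\mathcal I$. The bound for $B$ follows from $\partial_zB[v]=-\sum_jz_j\nabla^2f_j[v]$, part (a), and the bound for $Q$. ∎

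### C.2 Proof of Lemma B.2

Let $\vartheta=1/(\beta\kappa)<1$. Let $T$ be the product of a standard positive $\vartheta$-stable variable and an independent standard exponential raised to the power $1/\vartheta$. Then ${\rm E}e^{-TS}=1/(1+S^\vartheta)$ for $S\ge0$.

Put $\Gamma_j=(G_j+\log T)/\beta$, where the $G_j$ are independent standard Gumbel variables. Then
$$\Pr(x+\Gamma\le0)={\rm E}\exp\Big(-T\sum_je^{\beta x_j}\Big)=\psi\{m(x)\}.$$
In particular, $\Gamma_1/\kappa$ is standard logistic. Finally, ${\rm E}\max_j|\Gamma_j-\Gamma_1|\le C\ell/\beta\le C\kappa$. ∎

### C.3 Proof of Lemma B.3

The left side is continuous in $\Sigma$, and the event on the right is closed. We may therefore assume that $\Sigma$ is nonsingular. By Lemma B.2, conditioning on $\Gamma$, and scaling, it suffices to treat $u(x)=\Pr(x+Z\le0)$, with $\Gamma=0$ and $t=1$.

Write $Z_j=v_j\cdot\zeta$, with linearly independent unit vectors $v_j$. Let $P=\{\zeta:v_j\cdot\zeta\le-x_j\text{ for all }j\}$. The face of $P$ on which constraints $j$ and $k$ are tight has the form $z_{jk}+P_{jk}$. Here $z_{jk}\in{\rm span}(v_j,v_k)$, and $P_{jk}$ lies in the orthogonal complement, where it has Gaussian measure $\gamma_{jk}$.

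Let $\vartheta_{jk}$ be the angle between $v_j$ and $v_k$, and put $S_{jk}=\gamma_{jk}e^{-\|z_{jk}\|_2^2/2}/(2\pi)$. Then $B_{jk}=S_{jk}/\sin\vartheta_{jk}$. So the $(j,k)$ term of $R$ equals
$$\sqrt{1-\cos\vartheta_{jk}}\,S_{jk}\le\vartheta_{jk}S_{jk}.$$
Pairs with $\|z_{jk}\|_2>2\sqrt\ell$ contribute at most $d^2e^{-2\ell}$ in total.

For each other pair, let $N_{jk}$ be the set of strictly positive combinations of $v_j$ and $v_k$ with length at most $\ell^{-1/2}$. This sector has area $\vartheta_{jk}/(2\ell)$, so
$$\gamma(z_{jk}+P_{jk}+N_{jk})\ge e^{-5/2}\,\vartheta_{jk}S_{jk}/(2\ell).$$
For a point in this set, the displacement from its nearest point in $P$ is its component in $N_{jk}$. By linear independence, the sets for different pairs are disjoint. All of them lie in $\{0\le\max_j(x_j+v_j\cdot\zeta)\le\ell^{-1/2}\}$. Summing over pairs proves the lemma. ∎

### C.4 Proof of Lemma B.4

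Since $f_j\le1/b$, we have $1+f_j/\eta\le e^{3\ell}$, which bounds $y_j$.

Let $D={\rm diag}(f_j+\eta)$ and $L=D^{-1}B$, so that $\nabla y=-\epsilon L$. By Lemma B.1(a), each row of $\epsilon L$ has $\ell_1$ norm at most $5\epsilon\beta/2\le1/2$. The contraction principle and the implicit function theorem give the claims about $\nu$. They also show that $\nu$ is continuous in $t\in[0,1]$ and smooth for $t>0$.

The Jacobian of $\nu$ is $J=(I-\sigma\epsilon L)^{-1}$. Both $L$ and $J$ are self-adjoint for the inner product $\langle v,w\rangle_D=v^\top Dw$. The eigenvalues of $J$ lie in $[2/3,2]$.

(a) We have $f_j=\eta(e^{y_j/\epsilon}-1)$, so the differential of $\epsilon f_j-\eta y_j$ is $f_j\,dy_j$. The terms in $dy$ therefore cancel in the differential of $\widetilde u$. What remains is $\nabla u(\nu)\cdot d\mu+(\partial_tu)(\nu)\,dt$, and $\partial_tu=\frac12{\rm tr}(\Sigma B)$.

(b) We have $0\le\epsilon f_j-\eta y_j\le\epsilon f_j$. Since $\|y\|_\infty\le\kappa$ and $|\omega'|\le\omega/\kappa$, we have $f\le ef(\nu)$ on the segment from $\nu$ to $\mu$. Hence $|u(\mu)-u(\nu)|\le3e\,\epsilon\ell f(\nu)$.

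(c) By (a), $\nabla^2\widetilde u=BJ$. Since $J=I+\sigma\epsilon JL$,
$$\sigma(\nabla^2\widetilde u-B)[v]=\epsilon\langle Lv,JLv\rangle_D\ge\tfrac23\epsilon\|Lv\|_D^2,\qquad\|Lv\|_D^2=\sum_j\frac{f_j^2}{f_j+\eta}(\partial_v\log f_j)^2 .$$
Now use $f_j^2/(f_j+\eta)\ge f_j-\eta$, together with
$$\eta\sum_j(\partial_v\log f_j)^2\le\tfrac{25}4\eta d\beta^2\|v\|_2^2\le\|v\|_2^2/d .$$

(d) We have $\nabla V=(\nabla^2f)J$, so the difference equals $\sigma\epsilon\,v^\top(\nabla^2f)w$ with $w=JLv$. By Lemma B.1(a), $-Q\preceq\nabla^2f\preceq Q$. Hence $|v^\top(\nabla^2f)w|\le\sqrt{Q[v]Q[w]}$. The same lemma gives
$$Q[w]\le8\beta^2\|w\|_D^2\le32\beta^2\|Lv\|_D^2\le32\beta^2Q[v].\qquad∎$$

### C.5 Proof of Lemma B.5

The point $\mu-\sqrt s\,\xi_i$ is $\mu$ with $X_i$ replaced by $X_i'$. By exchangeability and ${\rm E}X_i=0$,
$${\rm E}\{X_i\cdot V(\mu)\}=\tfrac12{\rm E}\big[\xi_i\cdot\{V(\mu)-V(\mu-\sqrt s\,\xi_i)\}\big].$$
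Summing over $i$ gives the identity.

Let $\mu_i=\mu-\sqrt sX_i$, $\nu_i=\nu(\mu_i)$ and $\Sigma_i={\rm Cov}(X_i)$. Both $\mu$ and $\mu-\vartheta\sqrt s\,\xi_i$ are within $b$ of $\mu_i$ in $\|\cdot\|_\infty$. So their images under $\nu$ are within $2b\le1/\beta$ of $\nu_i$. Since $\nu_i$ is independent of $\xi_i$,
$$\tfrac12{\rm E}\,G(\nu_i)[\xi_i]={\rm E}\,{\rm tr}\{\Sigma_iG(\nu_i)\}.$$

By Lemma B.1(b), both $\mathcal S(G\circ\nu)$ and $\overline G$ differ from $\sum_i{\rm E}\,{\rm tr}\{\Sigma_iG(\nu_i)\}$ by at most
$$c_G\sum_i{\rm E}\,{\rm tr}\{\Sigma_iQ(\nu_i)\}.$$
Here $c_G=C\beta b$ for $G=Q$ or $G=\mathcal I$, and $c_G=Cb$ for $G=B$. The last sum is at most $C\overline Q$, because $Q(\nu_i)\preceq CQ(\nu)$. ∎

### C.6 Proof of Lemma B.6

Let $Y=\sqrt sW+\sqrt tZ$ and $x=\nu+\sqrt tZ=Y-a-\sigma y(\nu)$. In this proof, $m$ and $p$ are evaluated at $x$, and $B$ and $R$ at $\nu$.

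**Step 1: Anti-concentration.** Conditioning on $Z$ shows that the orthant probabilities of $Y$ and $Z$ differ by at most $\rho$. By (F1), for every vector $a'$ and every interval $E$ of length at least $\kappa$,
$$\Pr\{\max_j(Y-a')_j\in E\}\le C|E|\Lambda. \tag{3}$$
Also, $|m-\max_j(Y-a)_j|\le2\kappa$. Summing (3) over intervals of length $\kappa$ gives ${\rm E}f(\nu)={\rm E}\,\omega(m)\le C\Lambda$. This argument also applies at $s=0$ and $s=1$.

**Step 2: Bounds on $B$.** Gaussian integration by parts gives $(\Sigma B)_{jj}=-t^{-1/2}{\rm E}\{Z_j\omega(m)p_j\mid W\}$. We have $\omega\le1/b$ and ${\rm E}(\|Z\|_\infty-2\sqrt\ell)_+\le Cb$. Therefore
$${\rm E}\sum_j|(\Sigma B)_{jj}|\le t^{-1/2}\,{\rm E}\{\|Z\|_\infty\omega(m)\}\le C\Lambda\sqrt{\ell/t}. \tag{4}$$

For $j\ne k$, we have $B_{jk}={\rm E}[\{\beta\omega(m)-\omega'(m)\}p_jp_k\mid W]\ge0$. Let
$$R'=\sum_{j<k}(1-\Sigma_{jk})B_{jk}=\tfrac12\{B[\mathbf 1]-{\rm tr}(\Sigma B)\}.$$
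Since $B[\mathbf 1]=-{\rm E}\{\omega'(m)\mid W\}$, Step 1 and (4) give
$${\rm E}R'\le C\Lambda\big(1/\kappa+\sqrt{\ell/t}\big). \tag{5}$$

We claim that
$${\rm E}R\le C\Lambda\sqrt{\ell/t}. \tag{6}$$
If $\sqrt{t/\ell}\le\kappa$, this follows from (5) and $R\le\sqrt2R'$. Otherwise we use Lemma B.3. Its event implies $|\max_j(Y-a+\Gamma)_j|\le2\sqrt{t/\ell}$. By (3), applied given $\Gamma$, this has probability at most $C\Lambda\sqrt{t/\ell}$. The last term in Lemma B.3 is at most $1$, because $t\ge b^2$. This proves (6).

**Step 3: Integration by parts in $Y$.** Apply Lemma B.5 to the field $V$ of Lemma B.4(d), and use $\nabla^2f=2\mathcal I-Q$ and $b\le\epsilon$. This gives
$$\big|{\rm E}\{\sqrt sW\cdot\nabla f(\nu)\}-s\,\overline{\nabla^2f}\big|\le C\epsilon\beta\,\overline Q .$$
Here $\nabla f(\nu)={\rm E}\{\omega'(m)p\mid W\}$. Gaussian integration by parts gives ${\rm E}\{\omega'(m)\,p\cdot\sqrt tZ\}=t\,\overline{\nabla^2f}$. Adding the two, we get
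$$-\overline{\nabla^2f}\le-{\rm E}\{\omega'(m)\,p\cdot Y\}+C\epsilon\beta\,\overline Q. \tag{7}$$

Since $p\cdot x=m+\beta^{-1}\sum_jp_j\log p_j$, we have $|p\cdot(Y-a)|\le|m|+2\kappa$. Splitting according to whether $|m|\le2\kappa\ell$ gives
$${\rm E}|\omega'(m)\,p\cdot(Y-a)|\le{\rm E}\{\omega(m)(|m|/\kappa+2)\}\le C\ell\Lambda .$$
Since $\partial_jf=-\sum_kB_{jk}$, the remaining part of the expectation in (7) is
$$-{\rm E}\{\omega'(m)\,p\cdot a\}={\rm E}\sum_ja_j(\Sigma B)_{jj}+{\rm E}\sum_{j<k}(a_j+a_k)(1-\Sigma_{jk})B_{jk}. \tag{8}$$
By (4), the first term is at most $C\ell\Lambda/\sqrt t$.

**Step 4: The sum over pairs.** Let $C_0$ be a large absolute constant. Call a pair *regular* if
$$a_j+a_k\le C_0\big\{\sqrt{(1+\Sigma_{jk})\ell}+\kappa\ell\big\}.$$
By (5), (6) and $\kappa\sqrt\ell\le1$, the regular pairs contribute to (8) at most
$$C_0\big(\sqrt\ell\,{\rm E}R+\kappa\ell\,{\rm E}R'\big)\le C\ell\Lambda/\sqrt t .$$

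Consider any other pair. By Bernstein's inequality, with probability at least $1-e^{-4\ell}$,
$$Y_j+Y_k\le C\big\{\sqrt{(1+\Sigma_{jk})\ell}+b\ell\big\}.$$
For $C_0$ large enough, this implies $x_j+x_k\le-8\kappa\ell$. Since $p_j=e^{\beta(x_j-m)}\le e^{(x_j-m)/(2\kappa)}$ and $\omega(m)\le\kappa^{-1}e^{m/\kappa}$, we have
$$\omega(m)p_jp_k\le\kappa^{-1}\min\big\{1,e^{(x_j+x_k)/(2\kappa)}\big\}.$$
Thus ${\rm E}B_{jk}\le4\beta\kappa^{-1}e^{-4\ell}\le4b^{-2}e^{-4\ell}$. Such pairs contribute at most $C\sqrt\ell\,d^2b^{-2}e^{-4\ell}\le C$ in total.

Combining these bounds with (1) and (7) gives
$$\overline Q\le2\overline{\mathcal I}+C\epsilon\beta\,\overline Q+C\ell\Lambda/\sqrt t .$$
Since $\epsilon\beta=K_1/K_2$, the middle term is at most $\overline Q/2$ when $K_2/K_1$ is large. ∎

## D Proof of Theorems in the Main Paper

### D.1 Proof of Theorem 3.1

Replacing $X_i$ by $(X_i,-X_i)$ turns closed rectangles into orthants and changes $\ell$ by a bounded factor. Other rectangles are monotone limits of closed ones. So it suffices to bound $\rho$.

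**Step 1: Smoothing.** By Bernstein's inequality and the Gaussian tail bound, each of $\|W\|_\infty$ and $\|Z\|_\infty$ reaches $4\sqrt\ell$ with probability at most $b$. Clipping a near-maximizer of $|\Delta|$ therefore gives $a^0$ with $\|a^0\|_\infty\le4\sqrt\ell$ and $|\Delta(a^0)|\ge\rho-3b$.

Let $r=4{\rm E}\|\Gamma\|_\infty\le C\kappa$. Suppose $\Delta(a^0)\ge0$, and put $a=a^0+r\mathbf 1$. With probability at least $3/4$, we have $a^0\le a-\Gamma\le a^0+2r\mathbf 1$. On this event, (F1) gives $\Delta(a-\Gamma)\ge\Delta(a^0)-Cr\sqrt\ell$. Off it, $\Delta(a-\Gamma)\ge-\rho$. If $\Delta(a^0)<0$, argue symmetrically with $a=a^0-r\mathbf 1$.

By Lemma B.2, ${\rm E}\Delta(a-\Gamma)={\rm E}u_0(W-a)-u_1(-a)$. In both cases $\|a\|_\infty\le C\sqrt\ell$, and
$$\rho\le2\,|{\rm E}u_0(W-a)-u_1(-a)|+C\kappa\sqrt\ell. \tag{9}$$

**Step 2: Interpolation.** Fix $\sigma\in\{-1,1\}$, and let $\Psi(s)={\rm E}\,\widetilde u_{1-s}(\sqrt sW-a)$. This function is continuous on $[0,1]$. On $(0,1)$, Lemmas B.4(a) and B.5 give
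$$2\Psi'(s)=\mathcal S(\nabla^2\widetilde u)-\overline B .$$
By Lemma B.4(c), Lemma B.5 and $\epsilon\beta\le1$, there is an absolute constant $C_1$ such that
$$2\sigma\Psi'(s)\ge\tfrac23\epsilon\,\overline{\mathcal I}-C_1b\,\overline Q-\epsilon .$$

Choose $K_1\ge6C_1$, and then choose $K_2$ so that Lemma B.6 applies. The terms in $\overline{\mathcal I}$ then have a nonnegative total coefficient, and so
$$2\sigma\Psi'(s)\ge-C\epsilon\ell\Lambda/\sqrt{1-s}.$$
The right side is integrable. Hence $\sigma\{\Psi(1)-\Psi(0)\}\ge-C\epsilon\ell\Lambda$.

By Lemmas B.4(b) and B.6, replacing $\widetilde u$ by $u$ at either endpoint costs at most $C\epsilon\ell\Lambda$. Using both signs of $\sigma$, we obtain
$$|{\rm E}u_0(W-a)-u_1(-a)|\le C\epsilon\ell\Lambda .$$

**Step 3: Closing the recursion.** Substituting into (9) gives
$$\rho\le C(K_1/K_3)\rho+CK_3b\ell^{3/2}.$$
Choose $K_3$ so that the coefficient of $\rho$ on the right is at most $1/2$. ∎

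### D.2 Proof of Corollary 3.2

We may assume that $b\ell^{5/2}$ is small. Since $nb^2\ge1/2$, this makes $n$ large.

Let $\widetilde X_{ij}$ be $X_{ij}1\{|X_{ij}|\le12b\ell\}$ minus its mean, and let $\widetilde W=\sum_i\widetilde X_i$. Then
$${\rm E}\|W-\widetilde W\|_2^2\le Cdnb^2e^{-6\ell}\le Cn^{-4}.$$
Let $(Z,\widetilde Z)$ be centered Gaussian with the covariance of $(W,\widetilde W)$. Outside an event of probability $C/n$, both $\|W-\widetilde W\|_\infty$ and $\|Z-\widetilde Z\|_\infty$ are at most $1/n$.

The coordinates of $\widetilde W$ have variance at least $1/4$. After standardizing, Theorem 3.1 applies to $\widetilde W$ with $48b\ell$ in place of $b$. By (F1), the shifts by $1/n$ cost at most $C\sqrt\ell/n$. ∎

### D.3 Proof of Theorem 3.3

Let $\delta=b\ell^{3/2}$, which we may assume is below a small absolute constant. Put $U=\Phi_{\widehat\Sigma}(c)$. By Bernstein's inequality, the event $\mathcal G=\{\min_j\widehat\Sigma_{jj}\ge1/2\}$ fails with probability at most $2d\exp\{-1/(10b^2)\}$.

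**Step 1: The mean.** Let $\varepsilon_i$ be independent random signs. Apply Theorem 3.1 to $\sum_i\varepsilon_iX_i$ twice: once unconditionally, and once given the data on $\mathcal G$. The two covariances are $\Sigma$ and $\widehat\Sigma$. It follows that $|{\rm E}U-\Phi_\Sigma(c)|\le C\delta$.

**Step 2: Deleting one cluster.** Given the data, let
$$P=\Big\{g\in\mathbb R^n:\Big\|\sum_ig_iX_i\Big\|_\infty\le c\Big\},\qquad\varphi_i(z)=\Pr(g\in P\mid g_i=z).$$
Then $\varphi_i$ is even and log-concave, and $U={\rm E}_g\varphi_i(g_i)$. By Anderson's inequality, replacing $X_i$ by any vector gives a value of $U$ that is at most $\varphi_i(0)$. So (F3) applies to $\Xi=-\max(U,1/3)$ with
$$\lambda_i=\{\varphi_i(0)-U\}\,1\{\varphi_i(0)>1/3\}.$$

Work on $\mathcal G$. By (F1), $\varphi_i$ is $Cb\sqrt\ell$-Lipschitz, so $\lambda_i\le Cb\sqrt\ell$. If $\varphi_i(0)>1/3$, then $\varphi_i(1)\ge\varphi_i(0)/2$. Log-concavity then gives
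$$\varphi_i(0)-\varphi_i(1)\le2\{\varphi_i(1)-\varphi_i(2)\}.$$
Let $\phi$ be the standard normal density. We compare
$$\varphi_i(0)-U=\int_0^\infty|\varphi_i'(z)|\Pr(|g_i|>z)\,dz\qquad\text{with}\qquad\alpha_i:=\int_0^\infty|\varphi_i'(z)|\,2z\phi(z)\,dz .$$
For $z\ge1$ we have $\Pr(|g_i|>z)\le2z\phi(z)$. The log-concavity bound handles $z\le1$. Hence $\lambda_i\le C\alpha_i$.

**Step 3: Summing the squares.** The polyhedron $P$ has at most $2d$ facets. Let $S_j$ be the Gaussian surface area of facet $j$, and let $z_j$ be its Gaussian barycenter. On $\mathcal G$, every coordinate of every unit normal is at most $2b$ in absolute value. Integration by parts and the divergence theorem give
$$\alpha_i=\int_P(1-g_i^2)\,d\gamma\le2b\sum_jS_j|z_{ji}| .$$

By Jensen's inequality, a set of Gaussian measure $q$ has a barycenter of squared length at most $2\log(1/q)$. Applying this within the hyperplane of facet $j$ gives $\|z_j\|_2^2\le2\log(1/S_j)$. By (F1), $\sum_jS_j\le C\sqrt\ell$. Splitting according to whether $S_j\ge e^{-2\ell}$ gives $\sum_jS_j\log(1/S_j)\le C\ell^{3/2}$. By Cauchy–Schwarz, on $\mathcal G$,
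$$\sum_i\lambda_i^2\le Cb^2\Big(\sum_jS_j\Big)\Big(\sum_jS_j\|z_j\|_2^2\Big)\le Cb^2\ell^2 .$$

**Step 4: Concentration.** Take $p=2\ell$. Off $\mathcal G$, use $\lambda_i\le1$. Since $b^{-2}=\ell^3/\delta^2$ and $\delta$ is small, $\sqrt n\Pr(\mathcal G^c)^{1/p}\le Cb$. Thus (F3) gives $\|\Xi-{\rm E}\Xi\|_p\le C\delta$. By Markov's inequality, $|\Xi-{\rm E}\Xi|\le C\delta$ with probability at least $1-e^{-2\ell}\ge1-b$.

By Step 1, $-{\rm E}\Xi\ge{\rm E}U\ge2/5-C\delta$. So on this event $-\Xi>1/3$, and hence $-\Xi=U$. In particular, $|{\rm E}\Xi+{\rm E}U|\le b$. Step 1 now completes the proof. ∎

### D.4 Proof of Theorem 3.4

We may assume that the sum in the claimed bound is small. Let $\widehat X_{ij}=\widehat\phi_{ij}/s_j$ and $\widehat\sigma_j=\widehat s_j/s_j$. By Bernstein's inequality, with probability at least $1-r_3-Cb$, the bounds in Assumption 2.2 hold and
$$\|W\|_\infty\le4\sqrt\ell,\qquad\max_j|\widehat\sigma_j-1|\le r_0:=r_2+Cb\sqrt\ell .$$
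Work on this event.

The statistic $T=\max_j|\widehat\theta_j-\theta_j|/\widehat s_j$ is within $C(r_1+r_0\sqrt\ell)$ of $\|W\|_\infty$. Also, $\sum_i(\widehat X_{ij}/\widehat\sigma_j-X_{ij})^2\le4r_0^2$ for every $j$. So, with conditional probability at least $1-b$, the maximum that defines $\widehat q$ is within $Cr_0\sqrt\ell$ of $\|\sum_ig_iX_i\|_\infty$.

For a large absolute constant $C_2$, choose $c_\pm$ with
$$\Phi_\Sigma(c_\pm)=1-\alpha\pm C_2b\ell^{3/2}.$$
Set $c_+=\infty$ if its target is at least $1$. Apply Theorem 3.3 at $c_-$ and $c_+$. Outside a further event of probability $2b$,
$$c_--Cr_0\sqrt\ell\le\widehat q\le c_++Cr_0\sqrt\ell .$$

Put $r=C(r_1+r_0\sqrt\ell)$. Up to an error $r_3+Cb$, the coverage $\Pr(T\le\widehat q)$ lies between $\Pr(\|W\|_\infty\le c_--r)$ and $\Pr(\|W\|_\infty\le c_++r)$. By Theorem 3.1 and (F1), both are within $C(b\ell^{3/2}+r\sqrt\ell)$ of $1-\alpha$. Finally, $r\sqrt\ell\le C(r_1\sqrt\ell+r_2\ell+b\ell^{3/2})$. ∎

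## References

Boucheron, S., Bousquet, O., Lugosi, G. and Massart, P. (2005). Moment inequalities for functions of independent random variables. *Annals of Probability* 33.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2013). Gaussian approximations and multiplier bootstrap for maxima of sums of high-dimensional random vectors. *Annals of Statistics* 41.

Chernozhukov, V., Chetverikov, D. and Kato, K. (2017). Central limit theorems and bootstrap in high dimensions. *Annals of Probability* 45.

Chernozhukov, V., Chetverikov, D., Kato, K. and Koike, Y. (2022). Improved central limit theorem and bootstrap approximations in high dimensions. *Annals of Statistics* 50.

Chernozhukov, V., Chetverikov, D. and Koike, Y. (2023). Nearly optimal central limit theorem and bootstrap approximations in high dimensions. *Annals of Applied Probability* 33.

Fang, X. and Koike, Y. (2021). High-dimensional central limit theorems by Stein's method. *Annals of Applied Probability* 31.

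Fang, X., Koike, Y., Liu, S.-H. and Zhao, Y.-K. (2023). High-dimensional central limit theorems by Stein's method in the degenerate case. Preprint.

Gao, Z. and Zhang, W. (2026). Cubic-root Gaussian approximation under unrestricted covariance. Preprint.

Helffer, B. and Sjöstrand, J. (1994). On the correlation for Kac-like models in the convex case. *Journal of Statistical Physics* 74.

Klivans, A., O'Donnell, R. and Servedio, R. (2008). Learning geometric concepts via Gaussian surface area. *Proceedings of FOCS*.

Kuchibhotla, A. K. and Rinaldo, A. (2020). High-dimensional CLT for sums of non-degenerate random vectors: $n^{-1/2}$-rate. Preprint.

Lopes, M. E. (2022). Central limit theorem and bootstrap approximation in high dimensions: near $1/\sqrt n$ rates via implicit smoothing. *Annals of Statistics* 50.

Nazarov, F. (2003). On the maximal perimeter of a convex set in $\mathbb R^n$ with respect to a Gaussian measure. *Geometric Aspects of Functional Analysis*, Lecture Notes in Mathematics 1807.

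Park, C. and Kang, H. (2019). A groupwise approach for inferring heterogeneous treatment effects in causal inference. arXiv:1908.04427.
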